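\documentclass[12pt, leqno]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newcommand{\C}{{\mathbf{C}}}
\newcommand{\Q}{{\mathbf{Q}}}
\newcommand{\Z}{{\mathbf{Z}}}
\newcommand{\PP}{{\mathbf{P}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\II}{{\mathcal{I}}}
\newcommand{\area}{{\mathcal{A}}}
\newcommand{\QED}{\hfill {\it Q.E.D.}}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{ex}[equation]{Example}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{mthm}[equation]{Main Theorem}
\newtheorem{prob}[equation]{Problem}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\title{Order of Entire Curves and Existence\\ of Rational Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\parindent12pt
\baselineskip17pt
\maketitle

\begin{abstract}
Let $f:\C\to X$ be an entire curve of order $\rho_f$ in a complex projective
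manifold. A problem of Noguchi from 1993, taken up again by Noguchi and
Winkelmann, asks whether $\rho_f<2$ forces $X$ to contain a rational curve.
We answer it in the negative:
{\it in every dimension $n\geq 6$ there is a projective manifold without
rational curves which carries an entire curve of order zero.}
The order function of this curve is asymptotic to $c(\log r)^2$, and its
Zariski closure is a threefold. By the classification of surfaces and a recent
theorem of Guo, Hou and Xie, the closure cannot have smaller dimension.
In the other direction we prove that a rational curve does exist if the order
function is $o(\log r\cdot\log\log r)$ and $X$ is defined over $\bar\Q$ or,
more generally, over a field of finite transcendence type.
\end{abstract}

\section{Introduction and main results.}

Let $X\subset\PP^N$ be a complex projective variety, and let $\omega$ be the
Fubini--Study form, normalized so that a line has area one. An {\it entire
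curve} in $X$ is a non-constant holomorphic map $f:\C\to X$. With
$\Delta(r)=\{|z|<r\}$ we write
\begin{equation}
\label{order}
\area_f(r)=\int_{\Delta(r)}f^*\omega,\qquad
T_f(r)=\int_1^r\area_f(t)\,\frac{dt}{t}.
\end{equation}
The {\it order} of $f$ is
$$
\rho_f=\limsup_{r\to\infty}\frac{\log T_f(r)}{\log r}.
$$
It does not depend on the embedding of $X$. For maps from $\C^m$ we use the
definitions of \cite{nw11}, and for Nevanlinna theory in general we refer to
\cite{nw14}. The word {\it curve} by itself means an irreducible algebraic
curve, and its {\it genus} is the genus of its normalization.

\begin{ex}
\label{examples}
\rm
(i) An entire curve with $T_f(r)=O(\log r)$ extends to $\PP^1$. Its image
therefore lies in a rational curve.

(ii) Every entire curve in an abelian variety has order at least $2$, because
the squared norm of the derivative of a lift to the universal cover is
subharmonic.

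(iii) Let $\wp$ be a Weierstrass function with period $2\pi i$. Then
$\wp\bigl(\log(z+\sqrt{z^2-1})\bigr)$ is a single-valued meromorphic function
on $\C$ whose order function grows like $(\log r)^2$
(Bank--Kaufman \cite{bk}).
\end{ex}

Noguchi and Winkelmann \cite{nw11} showed that a k\"ahler surface is rational
if it receives a differentiably non-degenerate meromorphic map from $\C^2$ of
order less than two. Campana and Winkelmann \cite{cw16} proved in every
dimension that a compact k\"ahler manifold receiving such a map is rationally
connected. They also constructed dense entire curves of order zero in all
rationally connected manifolds \cite{cw19}. Recently Liu, Wang and Wu
\cite{lww} characterized the existence of a rational curve in a projective
manifold by the mean dimension of its space of Brody curves.

It is natural to expect that one slowly growing entire curve already reveals a
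rational curve. This question goes back to Noguchi \cite{n93}, \S1.4, and is
Problem 4.2 of \cite{nw11}.

\begin{prob}
\label{nwprob}
Must a projective (or k\"ahler) manifold contain a rational curve as soon as it
carries an entire curve of order less than two?
\end{prob}

Our main result says that the answer is no, even for projective manifolds and
for order zero.

\begin{mthm}
\label{main}
For every $n\geq 6$ there are an $n$-dimensional projective manifold $X$ with
ample canonical bundle and an entire curve $f:\C\to X$ such that
\begin{enumerate}
\item[{\rm (i)}] $X$ contains no rational curve;
\item[{\rm (ii)}] $T_f(r)=c(\log r)^2+O(\log r)$ with $c>0$, and hence
$\rho_f=0$;
\item[{\rm (iii)}] the Zariski closure of $f(\C)$ has dimension three.
\end{enumerate}
More generally, let $g\geq0$ and $n\geq 2g+6$. Then there are $X$ and $f$ with
{\rm (ii)} such that $K_X$ is ample, $X$ contains no curve of genus at most $g$,
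and the Zariski closure of $f(\C)$ has dimension $g+3$.
\end{mthm}

Replacing the entire curve by a map of large rank does not help.

\begin{cor}
\label{rank}
For every $m\geq1$ there is a projective manifold without rational curves which
receives a holomorphic map from $\C^m$ of generic rank $m$ and of order zero.
\end{cor}

The dimension in (iii) is the least possible.

\begin{thm}
\label{surf}
Let $f$ be an entire curve in a projective variety with $\rho_f<2$. If the
Zariski closure of $f(\C)$ has dimension at most two, then it contains a
rational curve.
\end{thm}

For surfaces of general type the proof quotes the recent preprint \cite{ghx} of
Guo, Hou and Xie. No other result of this paper depends on it.

It remains to ask how slowly $f$ has to grow in order to force a rational curve.
For a polynomial $a$ with integer coefficients let the {\it height} $h(a)$ be the
logarithm of the largest absolute value of a coefficient. A point $s\in\C^p$ has
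{\it finite transcendence type} if there is a $\tau>0$ such that
\begin{equation}
\label{type}
|a(s)|\geq\exp\bigl(-(2+\deg a+h(a))^\tau\bigr),\qquad
a\in\Z[t_1,\ldots,t_p]\setminus\{0\}.
\end{equation}
Almost every point of $\C^p$ has this property (Lemma \ref{ae}). We say that a
projective variety has finite transcendence type if it is defined over an
algebraic extension of $\Q(s)$ for such a point $s$. The case $p=0$ is allowed,
so all varieties over $\bar\Q$ are included.

\begin{thm}
\label{lower}
Let $X$ be a projective variety of finite transcendence type without rational
curves. Then for every entire curve $f$ in $X$ there is a $c>0$ such that
$$
T_f(r)\geq c\,\log r\cdot\log\log r
$$
for all large $r$.
\end{thm}

\begin{cor}
\label{both}
The manifold $X$ of the Main Theorem \ref{main} can be chosen of finite
transcendence type. Thus, for such manifolds, the growth which forces a rational
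curve lies between $\log r\cdot\log\log r$ and $(\log r)^2$.
\end{cor}

The slow curve of the Main Theorem lies on a singular Kummer variety. The tool
which turns this singular example into a smooth one is the following.

\begin{thm}
\label{key}
Let $V\subset\PP^n$ be an irreducible projective variety with $0<\dim V<n$ and
with only finitely many singular points. Let $\Gamma$ be a smooth projective
curve. Then there are an $n$-dimensional projective manifold $X$, a morphism
$\pi:X\to\Gamma^M$ for some $M$, and disjoint subvarieties
$V_1,\ldots,V_k\subset X$ $(k\geq1)$ isomorphic to $V$, such that $\pi$ is
constant on each $V_i$ and injective on $X\setminus\bigcup_iV_i$.
\end{thm}

\begin{rmk}
\rm
The absence of rational curves on a very general Kummer variety is a theorem of
Pirola \cite{pi}, and our entire curve is the function of Example
\ref{examples} (iii) with the elliptic curve replaced by an abelian variety.
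In dimension one the quotient by $\pm1$ is $\PP^1$. From dimension three on, the
rational curves disappear while the slow entire curve survives. The proof of
Theorem \ref{lower} uses the effective Nullstellensatz in the manner familiar
from transcendence theory.
\end{rmk}

\section{Proof of the Main Theorem.}

We use Kleiman's transversality theorem \cite{kl} in the following form. Let
$\phi:W\to\PP^M$ and $\psi:W'\to\PP^M$ be morphisms of irreducible complex
varieties. For general $\gamma\in\mathrm{PGL}_{M+1}(\C)$ the fiber product of
$\phi$ and $\gamma\circ\psi$ is empty or has pure dimension $\dim W+\dim W'-M$.
It is smooth if $W$ and $W'$ are smooth.

\medskip
{\bf (1) Proof of Theorem \ref{key}.}
We first contract $V$ to a point on a blow-up of $\PP^n$, and then pass to a
finite cover.

Choose $d\geq2$ such that $\II_V(d-1)$, and hence $\II_V(d)$, is globally
generated. Let $\delta$ be a general form of degree $d$. By Bertini's theorem
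the scheme $Z=V\cap\{\delta=0\}$ is smooth and avoids the singular points of $V$.
Let
$$
\beta:W\to\PP^n
$$
be the blow-up of $Z$. Then $W$ is a projective manifold. Let $E$ be the
exceptional divisor and $e$ the canonical section of $\OO_W(E)$. Since $Z$ is a
Cartier divisor on $V$, the strict transform $\tilde V$ of $V$ is isomorphic to $V$.

A form $G\in H^0(\II_V(l))$ defines a holomorphic section $G/e$ of
$\beta^*\OO(l)\otimes\OO_W(-E)$. We claim that
\begin{equation}
\label{base}
\tilde V=\bigl\{w\in W:\ (G/e)(w)=0\ \mbox{ for all }G\in H^0(\II_V(l))\bigr\},
\qquad l=d-1,\ d.
\end{equation}
This is clear outside $E$. At a point $x\in Z$ choose local coordinates in which
$\delta=y_0$ and $V=\{y_1=\cdots=y_b=0\}$. Then $\beta^{-1}(x)$ is a projective
space with coordinates $[y_0:\cdots:y_b]$, and it meets $\tilde V$ in the point
$[1:0:\cdots:0]$. If $G=\sum_{i\geq1}u_iy_i$ near $x$, then $G/e$ restricts on
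$\beta^{-1}(x)$ to the linear form $\sum_{i\geq1}u_i(x)y_i$. By global generation
these forms span $\langle y_1,\ldots,y_b\rangle$. This proves \eqref{base}.

Let $G_1,\ldots,G_M$ be a basis of $H^0(\II_V(d))$. The forms
$\delta,G_1,\ldots,G_M$ generate $\II_Z(d)$. Therefore
$$
\phi=[\delta/e:G_1/e:\cdots:G_M/e]:W\to\PP^M
$$
is a morphism, and $(\beta,\phi)$ embeds $W$ into $\PP^n\times\PP^M$.
Put $o=[1:0:\cdots:0]$. By \eqref{base} we have $\phi^{-1}(o)=\tilde V$ as sets.

We show that $\phi$ is injective on $W\setminus\tilde V$. Let $w\notin\tilde V$
and $\phi(w')=\phi(w)$. By \eqref{base} there is a $G\in H^0(\II_V(d-1))$ with
$(G/e)(w)\neq0$. The products $Gx_0,\ldots,Gx_n$ with the homogeneous coordinates
of $\PP^n$ are linear combinations of the $G_j$. Hence the vectors
$$
\bigl((G/e)\,x_0,\ldots,(G/e)\,x_n\bigr)
$$
at $w$ and at $w'$ are non-zero and proportional. This means that
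$\beta(w')=\beta(w)$. As $(\beta,\phi)$ is injective, $w'=w$.

A non-constant morphism $\Gamma\to\PP^1$ gives a finite surjective morphism
$$
\psi:\Gamma^M\to(\PP^1)^M\to\mathrm{Sym}^M\PP^1=\PP^M .
$$
By Kleiman's theorem, for general $\gamma$ the fiber product
$$
X'=\{(w,u)\in W\times\Gamma^M:\ \phi(w)=\gamma\psi(u)\}
$$
is smooth of pure dimension $n$. Let $\pi$ be its projection to $\Gamma^M$. The
set of points $u$ with $\gamma\psi(u)=o$ is finite and non-empty. Over each of
them the fiber of $\pi$ is $\tilde V\times\{u\}$. Every other fiber has at most
one point. We take for $X$ a connected component of $X'$ containing one of the
varieties $\tilde V\times\{u\}$. \QED

\medskip
{\bf (2) Kummer varieties.}
Let $A=\C^q/\Lambda$ be an abelian variety and $Y=A/\{\pm1\}$ its Kummer variety.
It is a normal projective variety with finitely many singular points.

\begin{thm}{\rm (Pirola \cite{pi})}
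\label{pirola}
Let $A$ be a very general principally polarized abelian variety of dimension
$q\geq3$. Then $Y$ contains no curve of genus less than $q-2$.
\end{thm}

\begin{lem}
\label{proj}
Let $n\geq2q$. There are a finite morphism $\mu:Y\to\PP^n$ and a finite subset
$\Sigma$ of $V=\mu(Y)$ such that $V\setminus\Sigma$ is smooth and $\mu$ is an
isomorphism over $V\setminus\Sigma$.
\end{lem}

{\it Proof.} Embed $Y$ into $\PP^N$ with $N>n$, and let $\mu$ be the projection
from a general linear subspace $P$ of codimension $n+1\geq2q+1$. The embedded
tangent spaces at the smooth points of $Y$ sweep out a set of dimension at most
$2q$. So $P$ misses this set and $Y$. Hence $\mu$ is finite, and it is an
immersion on the smooth locus.

The triples $(x,y,u)$ with distinct $x,y\in Y$ and with $u$ on the line through
$x$ and $y$ form a variety of dimension $2q+1$. By Kleiman's theorem only
finitely many of them have $u\in P$. Thus there are only finitely many pairs
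$x\neq y$ with $\mu(x)=\mu(y)$. Let $\Sigma$ consist of the images of these
points and of the singular points of $Y$. Over $V\setminus\Sigma$ the map $\mu$
is a proper injective immersion, and the lemma follows. \QED

\medskip
The next lemma holds for every abelian variety.

\begin{lem}
\label{slow}
Let $X$ be a projective variety and $\nu:A\to X$ a finite morphism with
$\nu(-a)=\nu(a)$. Let $\lambda\in\Lambda\setminus\{0\}$. Then
\begin{equation}
\label{curve}
f\left(\frac{w+w^{-1}}{2}\right)=\nu\left(\frac{\log w}{2\pi i}\,\lambda\right),
\qquad w\in\C^*,
\end{equation}
defines an entire curve in $X$ with $T_f(r)=c(\log r)^2+O(\log r)$, $c>0$.
If $A$ is simple, then $f(\C)$ is Zariski dense in $\nu(A)$.
\end{lem}

{\it Proof.} Since $\lambda$ is a period,
$\epsilon(w)=\frac{\log w}{2\pi i}\lambda$ is a holomorphic homomorphism
$\C^*\to A$. It satisfies $\epsilon(w^{-1})=-\epsilon(w)$, so $\nu\circ\epsilon$ is
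invariant under $w\mapsto w^{-1}$. The quotient map of this involution is
$J(w)=(w+w^{-1})/2$, a proper map $\C^*\to\C$ of degree two. Hence
$\nu\circ\epsilon=f\circ J$ with a holomorphic map $f:\C\to X$.

Write $\nu^*\omega=\omega_0+d\eta$, where $\omega_0$ is a translation invariant
$(1,1)$-form and $\eta$ is a smooth $1$-form on $A$. As $\nu$ is finite,
$\nu^*\OO(1)$ is ample, and so $\omega_0$ is positive. With $w=e^{x+i\theta}$ we
therefore have $\epsilon^*\omega_0=b\,dx\wedge d\theta$ for a constant $b>0$.
All the loops $\theta\mapsto\epsilon(e^{x+i\theta})$ have the same length in a flat
metric, so the integrals of $\eta$ over them are bounded. For the annulus
$R(t)=\{t^{-1}<|w|<t\}$, Stokes' theorem now gives
$$
\int_{R(t)}\epsilon^*\nu^*\omega=4\pi b\log t+O(1).
$$
For $t>1$ we have $R(t)\subset J^{-1}(\Delta(t))\subset R(3t)$. Since
$\epsilon^*\nu^*\omega\geq0$ and $J$ has degree two, it follows that
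$$
\area_f(t)=2\pi b\log t+O(1),\qquad T_f(r)=\pi b(\log r)^2+O(\log r).
$$
Finally, the Zariski closure of the subgroup $\epsilon(\C^*)$ is a non-zero abelian
subvariety of $A$. If $A$ is simple, it is all of $A$. \QED

\medskip
{\bf (3) Proof of the Main Theorem \ref{main}.}
We prove the general statement; the first one is the case $g=0$. Put $q=g+3$, so
that $n\geq2q$. Let $A$ be a very general principally polarized abelian variety of
dimension $q$. Then $A$ is simple, and by Theorem \ref{pirola} its Kummer variety
$Y$ has no curve of genus at most $g$.

Take $V\subset\PP^n$ as in Lemma \ref{proj}. It has finitely many singular
points. Every curve in $V$ is birational to a curve in $Y$, so it has genus
greater than $g$. Let $\Gamma$ be a smooth projective curve of genus $g+2$, and
let $\pi:X\to\Gamma^M$ and $V_1,\ldots,V_k$ be given by Theorem \ref{key}.

A curve in $X$ which lies in none of the $V_i$ is not contracted by $\pi$. It
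therefore dominates $\Gamma$ and has genus at least $g+2$. Thus $X$ contains no
curve of genus at most $g$, and in particular no rational curve.

The composite
$$
\nu:A\to Y\to V\cong V_1\subset X
$$
is finite and satisfies $\nu(-a)=\nu(a)$. Lemma \ref{slow} yields an entire curve
with property (ii) which is Zariski dense in $V_1$, and $\dim V_1=g+3$.

It remains to see that $K_X$ is ample. Since $\dim\pi(X)=n$, a suitable choice of
$n$ factors gives a generically finite surjection $X\to\Gamma^n$. Hence $K_X$ is
big. Write $K_X\sim_{\Q}H+F$ with $\Q$-divisors $H$ ample and $F$ effective. For a
small rational $\varepsilon>0$ the pair $(X,\varepsilon F)$ is klt. By the cone
theorem (\cite{km}, Theorem 3.7), $K_X+\varepsilon F$ is nef unless $X$ contains a
rational curve. So it is nef, and
$(1+\varepsilon)K_X\sim_{\Q}(K_X+\varepsilon F)+\varepsilon H$ is ample. \QED

\begin{rmk}
\rm
Since $\Gamma$ is hyperbolic, every entire curve in $X$ lies in one of the
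finitely many subvarieties $V_i$.
\end{rmk}

{\bf (4) Proof of Corollary \ref{rank}.}
With $X$ and $f$ as above, the manifold $X^m$ has no rational curve. The map
$F(z)=(f(z_1),\ldots,f(z_m))$ has generic rank $m$. Let $\alpha$ be the euclidean
k\"ahler form of $\C^m$, and give $X^m$ the product metric $\omega'$. Then
$$
\int_{\|z\|<t}F^*\omega'\wedge\alpha^{m-1}=O\bigl(t^{2m-2}\area_f(t)\bigr).
$$
Dividing by $t^{2m-1}$ and integrating, we find that the order function of $F$ is
$O((\log r)^2)$. \QED

\section{Proof of Theorem \ref{surf}.}

Let $Y$ be the Zariski closure of $f(\C)$, and suppose that it contains no
rational curve. If $Y$ is a curve, let $S$ be its normalization. If $Y$ is a
surface, it is not uniruled, and we let $S$ be its smooth minimal model; then
$\kappa(S)\geq0$. In both cases the birational map $\mu:S\to Y$ is a morphism,
because a point of indeterminacy would produce a rational curve in $Y$.

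The curve $f$ lifts to a Zariski dense entire curve $\tilde f:\C\to S$. The line
bundle $L=\mu^*\OO(1)$ is big, so $lL\sim H+F$ for some $l>0$, with $H$ ample and
$F$ effective. Since $\tilde f(\C)\not\subset F$, the First Main Theorem bounds
the order function of $\tilde f$ with respect to $H$ by $lT_f(r)+O(1)$.
Hence $\rho_{\tilde f}<2$. Moreover, $\mu$ contracts every rational curve of $S$.
So we have
\begin{equation}
\label{zero}
L\cdot R=0\quad\mbox{for every rational curve }R\subset S.
\end{equation}
We go through the classification (\cite{bpv}).

\begin{itemize}
\item
{\it $S$ is an elliptic curve, an abelian surface or a bielliptic surface.}
Then $\tilde f$ lifts to a finite \'etale cover which is an abelian variety.
This contradicts Example \ref{examples} (ii).

\item
{\it $S$ is a curve of genus at least two.} Then $S$ carries no entire curve.

\item
{\it $S$ is a K3 or an Enriques surface.} Let $S'\to S$ be the universal cover, a
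projective K3 surface, and let $L'$ be the pull-back of $L$. By the theorem of
Bogomolov and Mumford (\cite{mm}; see \cite{ll}, Theorem 1.1), every non-zero
effective divisor on $S'$ is linearly equivalent to a sum of rational curves.
Applying this to a very ample divisor $H'$, we get $L'\cdot H'=0$ from
\eqref{zero}. This is impossible, since $L'$ is big.

\item
{\it $S$ is a surface with $\kappa(S)=1$.} Let $\pi:S\to B$ be its elliptic
fibration and $\Phi$ a general fiber. As $L$ is big, $L\cdot\Phi>0$. By
\eqref{zero} no fiber consists of rational curves. By Kodaira's list, every fiber
is then a multiple of a smooth elliptic curve. Thus the Euler number of $S$
vanishes, and so does $\chi(\OO_S)$. Let $m_i$ be the multiplicities of the
multiple fibers, lying over points $b_i\in B$. The canonical bundle formula and
$\kappa(S)=1$ give
$$
2g(B)-2+\sum_i\left(1-\frac1{m_i}\right)>0 .
$$
So the orbifold $(B,(b_i,m_i))$ is uniformized by the unit disc. All
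multiplicities of $\pi\circ\tilde f$ over $b_i$ are divisible by $m_i$. Hence
this map lifts to the disc and is constant, which contradicts the density of
$\tilde f(\C)$.

\item
{\it $S$ is a surface of general type.} By \cite{ghx}, Theorem 1.1, every entire
curve in a smooth projective surface of general type lies in a rational or an
elliptic curve. Again this contradicts the density of $\tilde f(\C)$.
\end{itemize}

All cases are excluded, so $Y$ contains a rational curve. \QED

\section{Proof of Theorem \ref{lower}.}

Let $X\subset\PP^N$ be defined over an algebraic extension of $\Q(s)$, where
$s\in\C^p$ satisfies \eqref{type}. In particular the coordinates of $s$ are
algebraically independent. Let $X'$ be the union of the finitely many conjugates
of $X$ over $\Q(s)$. Each of them is obtained from $X$ by an automorphism of the
field $\C$, so $X'$ contains no rational curve. There are polynomials
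$G_j(t;x)\in\Z[t_1,\ldots,t_p][x_0,\ldots,x_N]$, finite in number and homogeneous
in $x$, such that
$$
X'=\{x\in\PP^N:\ G_j(s;x)=0\mbox{ for all }j\}.
$$
It suffices to prove that
\begin{equation}
\label{claim}
\area_f(r)\geq c\log\log r\qquad\mbox{for all large }r,
\end{equation}
because $T_f(r)\geq\frac12\area_f(\sqrt r)\log r$. A translation of the variable
does not affect \eqref{claim}, so we may assume that $f'(0)\neq0$.

We fix $r\geq2$ and let $D\geq1$ be the least integer with $D\geq\area_f(r)$.
The letters $c$ and $C$ denote positive constants which depend on $X$ and $f$ but
not on $r$. They may change from line to line.

\subsection{Analytic estimates.}

We approximate $f$ by a rational curve of degree at most $D$ in $\PP^N$. Regard
$f^*\omega$ as a measure $\sigma$ with smooth density on $\C$, and put
$$
v(z)=\int_{\Delta(r)}\log\left|1-\frac z\zeta\right|\,d\sigma(\zeta).
$$
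If $F_0:\C\to\C^{N+1}\setminus\{0\}$ is a holomorphic lift of $f$, then
$\log\|F_0\|-v$ is harmonic on $\Delta(r)$. Multiplying $F_0$ by a holomorphic
function without zeros, we obtain a lift $F$ on $\Delta(r)$ with $\log\|F\|=v$.
We have
$$
\log\left|1-\frac z\zeta\right|\leq\log(1+|z|)+\log^+\frac1{|\zeta|},
$$
and the integral of the last term is a constant independent of $r$. Therefore
$$
\|F(0)\|=1,\qquad\|F(z)\|\leq C(1+|z|)^D\quad(|z|<r).
$$
Write $F(z)=\sum_{k\geq0}a_kz^k$ with $a_k=(a_{k0},\ldots,a_{kN})$. Cauchy's
estimates on the unit circle, and on circles with radius tending to $r$, give
\begin{equation}
\label{coeff}
\|a_k\|\leq C\,2^D\min\{1,r^{D-k}\}.
\end{equation}
Let $P(z)=\sum_{k\leq D}a_kz^k$. For $|z|\leq1$ we get
$$
\|F(z)\|\leq e^{CD},\qquad\|F(z)-P(z)\|\leq e^{CD}/r .
$$
Since $G_j(s;F(z))=0$, it follows that $|G_j(s;P(z))|\leq e^{CD}/r$ for
$|z|\leq1$. By Cauchy's estimates again,
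\begin{equation}
\label{small}
\mbox{every coefficient of $G_j(s;P(z))$ has modulus at most $e^{CD}/r$.}
\end{equation}

As $\|a_0\|=1$, the number $\|a_0\wedge a_1\|$ is, up to a universal factor, the
Fubini--Study length of $f'(0)$. It is positive and independent of $r$. Hence
there are indices $i,i'$ with
\begin{equation}
\label{minor}
|a_{0i}a_{1i'}-a_{0i'}a_{1i}|\geq c .
\end{equation}

\subsection{Arithmetic estimates.}

We need the arithmetic Nullstellensatz with parameters of D'Andrea, Krick and
Sombra. The following rough consequence of their bounds, for the whole affine
space, is enough.

\begin{thm}{\rm (\cite{dks}, Theorem 4.28)}
\label{nss}
For $p\geq0$ and $d\geq1$ there is a constant $C_0$ with the following property.
Let $\Psi_1,\ldots,\Psi_m\in\Z[t_1,\ldots,t_p,\xi_1,\ldots,\xi_M]$, $m\leq M+1$,
have total degree at most $d$ and height at most $h$. Assume that, as polynomials
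in $\xi$, they have no common zero over the algebraic closure of $\Q(t)$. Then
there is an identity
$$
\alpha=g_1\Psi_1+\cdots+g_m\Psi_m,\qquad
\alpha\in\Z[t]\setminus\{0\},\quad g_l\in\Z[t,\xi],
$$
in which the degrees and heights of $\alpha$ and of the $g_l$ are at most
$(h+1)e^{C_0M}$.
\end{thm}

Introduce unknown vectors $b_0,\ldots,b_D$ with $N+1$ coordinates each, and one
more unknown $y$. We denote these $M=(N+1)(D+1)+1$ unknowns by $\xi$. Put
$Q(z)=\sum_{k\leq D}b_kz^k$. Let $\Phi_1,\ldots,\Phi_L\in\Z[t,\xi]$ be the
coefficients of the powers of $z$ in all the $G_j(t;Q(z))$, together with
$$
1-y\,(b_{0i}b_{1i'}-b_{0i'}b_{1i}).
$$
We have $M,L\leq CD$. The total degrees of the $\Phi_l$ are bounded by a number
$d$ independent of $D$. Their heights are at most $C$, since each of their
coefficients is a coefficient of some $G_j$ times a positive integer not
exceeding $d!$.

A common zero of the $\Phi_l(s,\xi)$ in $\C^M$ would give a non-constant rational
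map $[Q]:\PP^1\to X'$. There is no such map. As the coordinates of $s$ are
algebraically independent, the $\Phi_l$ have no common zero over the algebraic
closure of $\Q(t)$.

To apply Theorem \ref{nss} we reduce the number of equations. We choose
successively linear combinations $\Psi_1,\Psi_2,\ldots$ of the $\Phi_l$ with
coefficients in $\{0,1,\ldots,d^M\}$. Suppose that $k\leq M$ and that the zero
set of $\Psi_1,\ldots,\Psi_k$ is non-empty of pure dimension $M-k$. By B\'ezout's
inequality it has at most $d^M$ irreducible components. On each component some
$\Phi_l$ does not vanish identically. So the coefficient vectors of the
combinations which do vanish on this component lie in a hyperplane. A hyperplane
contains at most the fraction $1/(d^M+1)$ of the box $\{0,\ldots,d^M\}^L$. Hence
we can choose $\Psi_{k+1}$ which vanishes identically on no component. After
$m\leq M+1$ steps the zero set is empty. The $\Psi_l$ have degree at most $d$ and
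height at most $CD$. Theorem \ref{nss} now gives
\begin{equation}
\label{bezout}
\alpha=\sum_{l=1}^m g_l\Psi_l,\qquad\alpha\in\Z[t]\setminus\{0\},
\end{equation}
where $\alpha$ and the $g_l$ have degree and height at most $e^{CD}$.

\subsection{Comparing the estimates.}

We evaluate \eqref{bezout} at $t=s$ and at the point $\xi^0$ given by
$$
b_k=a_k\quad(0\leq k\leq D),\qquad y=(a_{0i}a_{1i'}-a_{0i'}a_{1i})^{-1}.
$$
By \eqref{coeff} and \eqref{minor} the coordinates of $\xi^0$ have modulus at most
$e^{CD}$. Each $g_l$ has at most $(e^{CD}+1)^{M+p}$ terms. Hence
$$
|g_l(s,\xi^0)|\leq\exp(e^{CD}).
$$
The last equation holds exactly at $\xi^0$, and the others are controlled by
\eqref{small}. So $|\Psi_l(s,\xi^0)|\leq e^{CD}/r$. Combining this with the lower
bound \eqref{type} for $\alpha(s)$, we obtain
$$
\exp(-e^{CD})\leq|\alpha(s)|\leq\frac{\exp(e^{CD})}{r}.
$$
Thus $\log r\leq e^{CD}$. Since $D\leq\area_f(r)+1$, this proves \eqref{claim}
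and Theorem \ref{lower}. \QED

\medskip
The following fact is well known. We include the short proof.

\begin{lem}
\label{ae}
Almost every $s\in\C^p$ has finite transcendence type.
\end{lem}

{\it Proof.} Fix a polydisc. Let $a\in\Z[t_1,\ldots,t_p]$ be non-zero of degree at
most $k$, where $k\geq1$, and let $0<\varepsilon\leq1$. We claim that the part of
the polydisc where $|a|<\varepsilon^{pk}$ has volume $O(k\varepsilon^2)$,
uniformly in $a$. For $p=0$ this part is empty. For $p\geq1$ let $a^*$ be the
leading coefficient of $a$ with respect to $t_p$. By induction
$|a^*|\geq\varepsilon^{(p-1)k}$ outside a set of volume $O(k\varepsilon^2)$. At the
remaining points, $|a|<\varepsilon^{pk}$ forces $s_p$ to lie within distance
$\varepsilon$ of one of the at most $k$ roots of $a(s_1,\ldots,s_{p-1},\cdot)$.
This proves the claim.

There are $\exp(O(k^{p+1}))$ polynomials with degree and height at most $k$. Take
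$\varepsilon=\exp(-k^{p+2})$. By the Borel--Cantelli lemma, for almost every $s$
and all large $k$, all the non-zero ones satisfy $|a(s)|\geq\exp(-pk^{p+3})$.
This implies \eqref{type} for a suitable $\tau$. \QED

\medskip
{\it Proof of Corollary \ref{both}.}
The manifold $X$ constructed in \S2 is defined over a finitely generated field.
Let $s'\in\C^p$ be a transcendence basis of this field. By Lemma \ref{ae} there is
a point $s\in\C^p$ of finite transcendence type, and there is an automorphism
$\rho$ of the field $\C$ sending $s'$ to $s$. The conjugate manifold $X^\rho$ has
finite transcendence type and ample canonical bundle. Its curves have the same
genera as those of $X$. The conjugate $\nu^\rho:A^\rho\to X^\rho$ is a finite
morphism from a simple abelian variety and is invariant under $-1$. So Lemma
\ref{slow} provides the required entire curve in $X^\rho$. \QED

\section{Problems.}

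The other problem of \cite{nw11}, whether a non-degenerate map of order less than
two forces unirationality, is not affected by our results. For Problem
\ref{nwprob} three questions remain.

Among projective manifolds the answer is positive in dimension at most two, by
Theorem \ref{surf}, and negative from dimension six on. In our examples the
Zariski closure of the entire curve is singular.

\begin{prob}
Does Problem \ref{nwprob} have a positive answer for projective manifolds of
dimension three, four or five? Does it if $f(\C)$ is Zariski dense in the
projective manifold $X$?
\end{prob}

We have not closed the gap between the two rates of Corollary \ref{both}.

\begin{prob}
Let $f$ be an entire curve in a projective manifold $X$ with
$T_f(r)=o((\log r)^2)$. Must $X$ contain a rational curve?
\end{prob}

Pirola's theorem concerns very general abelian varieties, and therefore gives no
example over a number field. The proof in \S2 would give one from any abelian
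variety over $\bar\Q$ whose Kummer variety has no rational curve.

\begin{prob}
Is there a projective manifold over $\bar\Q$ without rational curves which
carries an entire curve of order less than two?
\end{prob}

\end{document}
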